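# Category $\mathcal O$ of a conical symplectic resolution is standard Koszul

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Braden, Licata, Proudfoot and Webster that geometric category $\mathcal O$ is standard Koszul, for every conical symplectic resolution with a Hamiltonian $\mathbb C^\times$-action with isolated fixed points and for every quantization. For rational periods we also compute the Ext groups between standard and simple objects by a Kazhdan–Lusztig type recursion. The proof uses Hodge theory on spaces of broken orbits.

## 0. Introduction

Let $M$ be a conical symplectic resolution with conical torus $\mathbb S$. Let $\mathbb T=\mathbb C^\times$ act by Hamiltonian automorphisms, commuting with $\mathbb S$, with finite fixed set $I$. To the quantization $\mathcal D$ of period $\lambda\in H^2(M,\mathbb C)$, the paper [BLPW] attaches a highest weight category $\mathcal O_g(\lambda)$. Its simple, standard and costandard objects are $L_\alpha,\Delta_\alpha,\nabla_\alpha$ for $\alpha\in I$.

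**Theorem A.** *For all $M,\mathbb T,\lambda$, the category $\mathcal O_g(\lambda)$ is standard Koszul. That is, it is the module category of a positively graded algebra whose standard modules have linear projective resolutions and whose costandard modules have linear injective resolutions.*

This is [BLPW, Conjecture 5.18], which is assumed in the definition of symplectic duality there. By [ADL], it follows that $\mathcal O_g(\lambda)$ is Koszul and that its Koszul dual is highest weight for the opposite order. The same then holds for the algebraic category $\mathcal O_a(\lambda)$ whenever localization holds. We make no claim about $\mathcal O_a$ at other parameters.

For rational $\lambda$ we construct a perverse sheaf of vanishing cycles on the space $Z_{\alpha\gamma}$ of broken $\mathbb T$-orbits from $\alpha$ to $\gamma\ne\alpha$. Let $\mathsf b_{\alpha\gamma}(v)$ be $v$ times the Poincaré polynomial of its cohomology, and put $\mathsf b_{\alpha\alpha}=1$.

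**Theorem B.** *Let $\lambda$ be rational and put $\mathsf p_{\gamma\beta}=\sum_n v^n\dim\operatorname{Ext}^n(\Delta_\gamma,L_\beta)$. Then*
$$\mathsf b_{\alpha\gamma}=\sum_\beta \mathsf n_{\alpha\beta}\,\mathsf p_{\gamma\beta}$$
*for a unitriangular matrix $\mathsf n$ over $\mathbb N[v^{\pm1}]$ invariant under $v\mapsto v^{-1}$. Since $\mathsf p_{\gamma\beta}\in v\mathbb Z[v]$ for $\gamma\neq\beta$, this determines $\mathsf p$ recursively, and hence the classes $[L_\beta]=\sum_\gamma \mathsf p_{\gamma\beta}(-1)[\nabla_\gamma]$.*

**Previous results.** Koszulity was known family by family:

- flag varieties and parabolic-singular blocks [BGS, Ba];
- hypertoric varieties [BLPW2];
- cyclotomic Cherednik algebras and quiver varieties of finite and affine type A [SVV, RSVV, W1];
- Higgs and Coulomb branches of gauge theories, under suitable hypotheses [W2].

These proofs depend on a presentation of $M$ or of its quantization. For general $M$, Losev [L2] constructed a grading under additional assumptions, and reduced its Koszulity to a conjecture in characteristic $p$. Kuwagaki and Saito [KuS] proposed an approach through Hodge microsheaves and developed it for cotangent bundles and plumbings. To my knowledge the general conjecture was open.

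**Method and credit.** We degenerate the graph of the $\mathbb T$-action one level of fixed points at a time, using the interpolation of Drinfeld and Gaitsgory [DG]. This gives functors from perverse sheaves on an affine space to $\mathcal D$-modules. Their microlocal stalks are vanishing cohomology groups of projective spaces of broken orbits. Gluing the vanishing cycles follows ideas of [BBDJS, GS, KKPS]. Hard Lefschetz then gives a decomposition theorem, by an argument modelled on [BL]. Nearby cycles give a tilting object, as in [Na, Ca]. We grade its endomorphism ring by deforming it to an order in a semisimple algebra, in the spirit of Jantzen and Soergel.

## 1. Preliminaries

### 1.1. Notation

Let $X_\alpha$ and $Y_\alpha$ be the sets of $z$ with $tz\to\alpha$ as $t\to0$ and $t\to\infty$ respectively. They are Lagrangian affine spaces. Put $M^+=\bigsqcup X_\alpha$ and $M^-=\bigsqcup Y_\alpha$. We have $H_1(M,\mathbb Z)=0$ by [BLPW, 3.1].

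Fix an equivariant closed embedding $M\subset\mathbb P(V)\times V'$, where $V=\bigoplus V_w$ and $V'$ are $\mathbb T$-modules. Let $w_1<\dots<w_r$ be the weights $w$ for which $\mathbb P(V_w)\times V'$ contains a fixed point. A fixed point over $\mathbb P(V_{w_i})$ has *level* $l(\alpha)=i$.

The set $U_i=M\setminus\bigcup_{l(\gamma)>i}X_\gamma$ is open. If $l(\alpha)=i$, then $X_\alpha$ is closed in $U_i$ and $Y_\alpha\subset U_i$. The category $\mathcal O_g$ is highest weight for the order in which higher level means smaller [BLPW, 6.7]. It depends only on $\lambda$ modulo $H^2(M,\mathbb Z)$.

Let $A$ be the algebra of invariant sections of $\mathcal D$, and $\xi\in A$ the quantum moment map. Let $\Theta_\alpha$ be the Fock module at $\alpha$, viewed as an $A$-module [BLPW, §5.3], and let $\kappa_\alpha$ be its highest $\xi$-weight. After adding a large ample class to $\lambda$, localization holds and $\Theta_\alpha$ is costandard [BLPW, 5.21].

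The differences $\kappa_\alpha-\kappa_\beta$ are affine functions of $\lambda$ defined over $\mathbb Q$. Their linear parts are differences of weights of line bundles [BLPW, proof of 5.21; L2].

**In §§2–7 we assume that $\lambda$ is rational.** There we replace $\mathbb T$ by a finite cover and shift $\xi$, so that all $\kappa_\alpha$ are integers.

### 1.2. Analytic modules

We work with analytic DQ-modules [KS]. Scalars are tacitly extended to $k=\bigcup_n\mathbb C((\hbar^{1/n}))$, and we put $\mathcal O=\mathcal O_g\otimes k$. We use three standard facts.

**(D1)** A Darboux chart lifts locally to an isomorphism with the standard algebra $\widehat{\mathcal W}$ of a cotangent bundle, uniquely up to inner automorphism. Simple modules along a smooth Lagrangian are locally isomorphic and have only scalar endomorphisms. Thus two of them differ by a rank one local system. We write $\delta_K$ for the simple left or right module along a contractible Lagrangian $K$.

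**(D2)** For a holonomic right module $\mathcal N$ and a holonomic left module $\mathcal L$, the complex $\mathcal N\otimes^L\mathcal L$ is perverse. Its Verdier dual is $\mathbb D\mathcal L\otimes^L\mathbb D\mathcal N$ [KS, 7.2.3].

**(D3)** Forming $\mathcal N\otimes^L\mathcal L$ commutes with completed external product with a coherent module. Indeed, map a finite-dimensional model to the stalk complex. By the Baire and closed graph theorems, the cone is acyclic uniformly in the neighbourhood and the power of $\hbar$. This property survives completed tensor product with a nuclear Fréchet space.

Put $F_\alpha(\mathcal L)=\delta_{Y_\alpha}\otimes^L_{\mathcal D}\mathcal L$. Let $s_\alpha(\mathcal L)$ and $c_\alpha(\mathcal L)$ be its stalk and costalk at $\alpha$.

**Lemma 1.1.** *Let $\lambda$ be arbitrary.*

*(a) Analytification is exact on $\mathcal O$ and preserves all Ext groups.*

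*(b) An analytic module supported on $M^+$, with a $\xi$-stable $\mathbb S$-equivariant coherent lattice, comes from $\mathcal O_g$.*

*(c) On $D^b(\mathcal O)$ we have $s_\alpha=\operatorname{RHom}(-,\nabla_\alpha)^*$ and $c_\alpha=\operatorname{RHom}(\Delta_\alpha,-)$. For $\mathsf N\in\mathcal O_a$,*
$$s_\alpha(\mathbb L\mathrm{Loc}\,\mathsf N)=\operatorname{RHom}_A(\mathsf N,\Theta_\alpha)^*\otimes k. \tag{1}$$

*Proof.* Grade $\mathsf N$ compatibly with $A$ and choose a graded free resolution $\mathsf F$. Let $\mathsf E$ be either the stalk of $\delta_{Y_\alpha}$ at $\alpha$, or the analytic Čech complex of some $\mathcal L\in\mathcal O_g$ for a $\mathbb T$-stable affine cover. The unit circle acts on $\mathsf E\otimes_A\mathsf F$, respectively on $\operatorname{Hom}_A(\mathsf F,\mathsf E)$.

The action on $A$ is inner. So the infinitesimal generator is homotopic to the operator induced by the endomorphisms "grading minus $\xi$" of the two modules. A nonzero polynomial in the generator therefore kills the cohomology. By Fourier expansion, this polynomial is invertible on the complement of finitely many weight spaces. Hence we may replace $\mathsf E$ by the sum of its weight spaces.

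In the first case this sum is the restricted dual of $\Theta_\alpha$, tensored with $k$, which gives (1). In the second case it computes algebraic cohomology, by GAGA, because $M^+$ is projective over a cone contracted by $\mathbb T$. Translating $\lambda$ by a large ample class gives (a) and the formula for $s_\alpha$.

The duality $\mathbb D$ is a support-preserving anti-equivalence onto category $\mathcal O$ for $\mathcal D^{op}$ [L1], so it exchanges standards and costandards. The formula for $c_\alpha$ now follows from (D2).

For (b), recall that $M$ is projective over a cone contracted by $\mathbb S$. Thus $\mathbb S$-equivariant coherent analytic sheaves are algebraic, with the same $\mathbb S$-finite cohomology. By Serre vanishing, homogeneous sections of a high twist of the classical limit lift order by order in $\hbar$. The lattice is therefore a quotient of a finite sum of quantized line bundles [BPW, §5.1], and so is the kernel. Equivariant maps between such sums are algebraic. ∎

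Choose a generic point of each $X_\alpha$ and a Lagrangian disc $K_\alpha$ through it, transverse to $X_\alpha$. Let $m_\alpha(\mathcal L)$ be the stalk of $\delta_{K_\alpha}\otimes^L\mathcal L$ at that point, and put $m=\bigoplus m_\alpha$. On holonomic modules supported on $M^+$, the functor $m$ is exact by (D2). It is faithful, because $\dim m_\alpha$ is the multiplicity along $X_\alpha$. Choose similar discs $K'_\alpha$ for $M^-$.

## 2. Broken orbits

### 2.1. The spaces

For each level $i$, define a locally closed subvariety of $M\times M\times\mathbb A^1$ by
$$\Gamma_i=\{(z,q^{-1}z,q):q\ne0\}\ \cup\bigsqcup_{l(\alpha)=i}Y_\alpha\times X_\alpha\times\{0\}.$$
Take equivariant Darboux coordinates $(y,x)$ at $\alpha$, with $Y_\alpha=\{x=0\}$. Near $(\alpha,\alpha,0)$, the set $\Gamma_i$ is given by
$$y_j'=q^{d_j}y_j,\qquad x_j=q^{d_j}x'_j,\qquad d_j>0. \tag{2}$$
The action of $\mathbb T^2$ moves any point with $q=0$ into such a chart. Hence $\Gamma_i\to\mathbb A^1$ is smooth. Also, $\Gamma_i$ lifts to a smooth Lagrangian in $M\times M^{op}\times T^*\mathbb A^1$, with local generating function $\sum q^{d_j}y_jx_j'$.

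We have $H_1(\Gamma_i)=0$, since $M\times\mathbb C^\times$ is open and dense in $\Gamma_i$ and the loop in $q$ bounds a disc.

Let $\mathcal Z=\Gamma_1\times_M\dots\times_M\Gamma_r$, with points $(z_0,\dots,z_r;q_1,\dots,q_r)$. The torus $\mathbb T^{r-1}$ acts by $z_i\mapsto h_iz_i$ and $q_i\mapsto h_{i-1}q_i/h_i$, where $h_0=h_r=1$.

**Lemma 2.1.** *This action is proper. The map $(z_0,z_r,\prod q_i)$ from the coarse quotient to $M\times M\times\mathbb A^1$ is projective.*

*Proof.* We may count every integer in an interval as a level. Indeed, a level without fixed points of $M$ has $q_i\neq0$ throughout and can be gauged away. It then suffices to treat $\mathbb P(V)\times V'$, with fixed components in place of fixed points, since $\mathcal Z$ is closed in the resulting space.

Each coordinate of $V'$ along a chain is determined by the $q_i$ and its value at $z_0$ or $z_r$, according to the sign of its weight. So we need only treat $\mathbb P(V)$, with weights $1,\dots,r$. Here $z_i=[v^{(i)}]$, where
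$$v^{(i)}_w=\prod_{j\le i}q_j^{\max(j-w,0)}\prod_{j>i}q_j^{\max(w-j,0)}\,u_w. \tag{3}$$
The conditions on $u\in V$ are that $u\ne0$ and $(q_i,u_i)\neq(0,0)$ for all $i$.

Including the scalars acting on $u$, we divide by $(\mathbb C^\times)^r$. It acts on $u_i$ with weight $e_i$ and on $q_i$ with weight $Le_i=2e_i-e_{i-1}-e_{i+1}$, where $e_0=e_1$ and $e_{r+1}=e_r$. Take the character $\theta=\sum e_i$.

If $u=0$, or if $q_i=u_i=0$ for some $i$, then $\theta$ is outside the cone of the weights present. Otherwise, let $J=\{i:u_i=0\}$, a proper subset. The block $L_{JJ}$ is positive definite with nonpositive off-diagonal entries, so its inverse is nonnegative. Hence $\theta$ is a strictly positive combination of the basis $\{Le_j\}_{j\in J}\cup\{e_i\}_{i\notin J}$.

Our open set is therefore both the stable and the semistable locus. The invariant ring is $\mathbb C[\prod q_i]$. ∎

### 2.2. The kernels

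The Hamiltonian action of $\mathbb T$ on $\mathcal D$ defines a simple module along the Lagrangian lift of $\Gamma_i|_{q\ne0}$. It is the family of graph bimodules, with $q\partial_q$ acting through $\xi$.

In a quantized chart (2), $\xi$ is a weighted Euler operator plus an integer. So this module is the restriction of the transfer bimodule of $(y,q)\mapsto(q^{d_j}y_j)$. Its monodromy around each component of $q=0$ is therefore trivial, and by (D1) it extends uniquely to a simple module $\mathcal K_i$.

By uniqueness, $\mathcal K_i$ is $\mathbb S$-equivariant and strongly $\mathbb T^2$-equivariant. For $l(\gamma)=i$ we have
$$\mathcal K_i/\mathcal K_iq\cong\bigoplus_{l(\beta)=i}\delta_{Y_\beta}\boxtimes\delta_{X_\beta},\qquad \delta_{Y_\gamma}\otimes^L_{\mathcal D}\mathcal K_i\cong\delta_{Y_\gamma}\boxtimes\Omega_{\mathbb A^1}((\hbar)). \tag{4}$$
In the second formula the tensor product is taken at $z'$. Both operations are transverse by (2), so they give simple modules along the indicated contractible Lagrangians.

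### 2.3. Chains

A *chain* consists of kernels $\mathcal K_{a+1},\dots,\mathcal K_{b-1}$, with points $z_a,\dots,z_{b-1}$, and two ends.

- The left end is $\delta_{X_\alpha}$ with $a=l(\alpha)$, or a disc module $\delta_{K'}$ with $a=0$.
- The right end is $\delta_{Y_\gamma}$ with $b=l(\gamma)$, or a disc module $\delta_K$ with $b=r+1$, or is *free*, with $b=r+1$.

A chain without a free end is *closed*. Let $Q$ be the affine space with coordinates $q_i$, $a<i<b$. Let $H$ be the torus moving all the $z_i$ except those at a disc end or a free end.

Let $\mathcal F$ be an $H$-equivariant perverse sheaf on $Q$, identified with a regular holonomic $D_Q$-module. If $a=0$ and $b=r+1$, we require $\mathcal F$ to be supported on $\prod q_i=0$. Define $P(\mathcal F)$ as the derived tensor product of the members of the chain over the copies of $\mathcal D$, tensored with $\mathcal F$ over $D_Q$.

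The action of $H$ is locally free along the support. In adapted Darboux coordinates, strongly equivariant modules are external products of their Hamiltonian reductions with functions or top forms on $H$ [KR, §2]. Hence $P(\mathcal F)[-\dim H]$ is the pullback of a complex $\bar P(\mathcal F)$ on the quotient stack, namely the tensor product of the reductions.

On the support, a disc end sits at the centre of its disc. By Lemma 2.1, a closed chain therefore gives a perverse sheaf on a Deligne–Mumford stack $Z=\tilde Z/H$ with projective coarse space. Put
$$\mathbb H^n(\mathcal F)=H^n(Z,\bar P(\mathcal F)).$$
For ends $\alpha,\gamma$ we write $Z_{\alpha\gamma}$ and $\mathbb H_{\alpha\gamma}$. For right end $\gamma$, summed over all left discs, we write $\mathbb H'_\gamma$.

With a free end, push $\bar P(\mathcal F)$ forward along the proper map $z_r$. Call the result $\Phi_\alpha(\mathcal F)$ for left end $\alpha$, and $\Phi'(\mathcal F)$ for the sum over all left discs.

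A good equivariant filtration of $\mathcal F$ gives a lattice in $\Phi_\alpha(\mathcal F)$, whose reduction modulo $\hbar$ is coherent by Grauert's theorem. By [KS, 1.6.4], applied as in [KS, 3.2.1], the lattice has coherent cohomology. It is $\mathbb S$-equivariant and strongly $\mathbb T$-equivariant. So $\Phi_\alpha(\mathcal F)$ has cohomology in $\mathcal O$, by Lemma 1.1(b).

We use two formal properties.

- *Microlocal stalks.* By proper base change, $m_\gamma$ of $\Phi_\alpha(\mathcal F)$ or $\Phi'(\mathcal F)$ is $\mathbb H(\mathcal F)$ for the chain closed by $K_\gamma$.
- *Factorization.* By (4) and (D3), for the skyscraper $\mathbb C_0$ at $q_i=0$,
$$P(\mathcal F_-\boxtimes\mathbb C_0\boxtimes\mathcal F_+)=\bigoplus_{l(\beta)=i}P(\mathcal F_-)\boxtimes P(\mathcal F_+), \tag{5}$$
where the chain is cut at $\beta$.

## 3. Twisted de Rham complexes and vanishing cycles

Hodge modules have complex coefficients: they are real mixed Hodge modules [S1, S2] with an action of $\mathbb C$. Let $\mathcal F$ be one on a complex manifold $X$, with underlying $D$-module $\mathcal M$. For a holomorphic function $f$, put
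$$P_f(\mathcal F)=\big(\Omega_X((\hbar))e^{f/\hbar}\otimes^L_{D_X}\mathcal M\big)\big|_{f=0}.$$
The vanishing cycles $\phi_f\mathcal F$ carry the semisimple monodromy $T_s$ and the nilpotent operator $N$. We raise weights by one on the part where $T_s\ne1$.

**Proposition 3.1.** *There is a natural isomorphism $\phi_f\mathcal F\otimes k\cong P_f(\mathcal F)$, compatible with biholomorphisms and closed embeddings.*

*There is also an exact functor $\natural$ on mixed Hodge modules with $(T_s,N)$. It commutes with proper direct images and changes neither the complex perverse sheaf, nor $T_s$, $N$ or the normalized weight filtration. The Künneth isomorphism $P_{f_1}\boxtimes P_{f_2}\cong P_{f_1+f_2}$ comes from an isomorphism*
$$\phi_{f_1}^\natural\boxtimes\phi_{f_2}^\natural\cong\phi^\natural_{f_1+f_2}$$
*that adds the operators $N$ and the normalized weights. On each pair of $T_s$-eigenspaces it is a Hodge isomorphism, up to a constant rank one twist.*

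*Proof.* **The comparison.** Fix a sufficiently divisible $\nu$ and put $\mathcal C=\mathbb C[\hbar^{\pm1/\nu},\log\hbar]$. Make it a $D$-module on the $\tau$-line by $\partial_\tau=\hbar^{-1}$ and $\tau=\hbar^2\partial_\hbar$. Under $\hbar^b\mapsto\tau^{b-1}/\Gamma(b)$ and its derivatives in $b$, it is the module of Nilsson functions modulo polynomials.

Let $\mathcal E=\mathcal M\otimes\mathcal Ce^{f/\hbar}$ be the pullback of $\mathcal M\boxtimes\mathcal C$ under the shear of $X\times\mathbb A^1$ by $f$. On it $\tau$ acts as $\hbar\nabla$, where $\nabla=\hbar\partial_\hbar-f/\hbar$.

Let $\iota$ be the inclusion of $\tau=0$, and $i$ that of $f=0$ in $X$. By the description of nearby cycles through Nilsson functions, $i^*\iota^!\mathcal E$ is the cone of $i^*\mathcal F[-1]\to\psi_f\mathcal F$. Thus
$$\phi_f\mathcal F=i^*\iota^!\mathcal E=\operatorname{fib}\big(\nabla\text{ on }\mathrm{DR}_X\mathcal E\big)\big|_{f=0}. \tag{6}$$
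With the usual Hodge structure on Nilsson functions, the first equality holds for Hodge modules, up to Tate twist.

Replacing $\mathcal O_X[\hbar^{\pm1}]$ by $\mathcal O_X((\hbar))$ does not change (6). To see this, filter by powers of $\log\hbar$ and fix an exponent $b$ modulo $\mathbb Z$. After rescaling by Gamma factors, $\hbar\nabla$ on the quotient becomes multiplication by $\tau-f$ on $\mathcal O_X[[\tau]]/\mathcal O_X[\tau]$. This map is injective with cokernel $(\hat{\mathcal O}_X/\mathcal O_X)f^{b-1}$, where the hat denotes $f$-adic completion. Tensoring that cokernel with $\mathcal M$ gives an acyclic de Rham complex, by the formal comparison theorem for regular holonomic modules [KK, Ch. 6].

So $\phi_f\mathcal F$ is the fibre of $\nabla$ on $P_f\otimes_{\mathbb C[\hbar^{\pm1}]}\mathcal C$. By Sabbah and Saito [SS, Theorems 2 and 3], the stalk cohomology groups of $P_f$ are finite-dimensional regular connections in $\hbar$, with the monodromy of $\phi_f$. Setting $\log\hbar=0$ in flat sections therefore gives an isomorphism $\phi_f\mathcal F\otimes k\to P_f$.

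**Products.** Multiplication in $\mathcal C$ need not respect the usual Hodge structure, so we choose another one. On modules where $\partial_\tau$ is invertible, additive convolution $*$ is tensor product over $\mathbb C[\hbar^{\pm1}]$. The modules
$$\mathcal G=\mathbb C[\hbar^{\pm1}]\hbar^{1/\nu},\qquad \mathcal J=\mathbb C[\hbar^{\pm1}]\langle1,\log\hbar\rangle$$
underlie the $!$-extensions of a Kummer variation and of the rank two logarithmic variation. Normalize $\mathcal J$ to contain the convolution unit, and put
$$\mathcal C^\natural=\bigoplus_{0\le j<\nu}\mathcal G^{*j}*\varinjlim\operatorname{Sym}^n_*\mathcal J.$$
Its underlying module is $\mathcal C$. Multiplication is now a Hodge morphism, except that $\mathcal G^{*\nu}$ is the unit twisted by a constant rank one structure of weight $\nu$. We normalize weights by subtracting $j$ on the $j$-th summand.

Define $\phi_f^\natural$ by (6), using $\mathcal C^\natural$. Admissible variations on $\mathbb C^\times$ are nilpotent orbits, so $\mathcal C^\natural$ is the monodromy-invariant part of $\mathcal C\otimes\phi_\tau\mathcal C^\natural$. Hence $\phi_f^\natural=(\phi_f)^\natural$, where
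$$\mathcal V^\natural=\ker\big(N\text{ on }(\mathcal V\otimes\phi_\tau\mathcal C^\natural)^{T_s}\big),$$
up to the normalizing twists. Each eigenspace of $\phi_\tau\mathcal C^\natural$ is a single infinite Jordan block, with weights rising in steps of two. This gives the stated properties of $\natural$.

Finally, the product of flat sections is the composite
$$\iota^!\mathcal E_1\boxtimes\iota^!\mathcal E_2\to\iota^!(\mathcal E_1*\mathcal E_2)\to\iota^!\mathcal E.$$
The first map is the counit for the origin of $\mathbb A^2$. The second is the shear of multiplication in $\mathcal C^\natural$. Both are morphisms of complexes of Hodge modules. On flat sections, $N$ is a constant multiple of the derivation $\partial/\partial\log\hbar$, so it is additive. ∎

## 4. Hodge theory of closed chains

We use two results.

**Saito's theorem.** Call $(\mathcal V,N)$ *polarized of centre $w$* if its weight filtration is the monodromy filtration centred at $w$, and some pairing on the underlying perverse sheaf, for which $N$ is skew, polarizes the primitive parts. The vanishing cycles of a polarized pure module of weight $w$ have this property. Under a projective morphism, such an object satisfies relative hard Lefschetz, and its $n$-th perverse direct image is polarized of centre $w+n$ [S1, §§5.2–5.3, especially 5.3.4–5.3.5].

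**Deligne's lemma.** Let $W^H$ be the monodromy filtration of $N$ relative to a filtration $W$. Let $\sigma$ be a grading of $W^H$ that preserves $W$ and satisfies $[\sigma,N]=-2N$. These data determine a canonical grading of $W$, which is functorial and compatible with tensor products [BPR, §6].

Let $\mathbf 1=\mathbb C_Q[\dim Q]$. Shift weights on $Q$ so that $\mathbf 1$ has weight $0$.

**Theorem 4.1.** *Consider a closed chain and an $H$-equivariant mixed Hodge module $\mathcal F$ on $Q$.*

*(a) $\mathbb H^n(\mathcal F)$ has a functorial grading, called weight, that splits the filtration $W_j=\operatorname{im}\mathbb H^n(W_{j-n}\mathcal F)$. The spectral sequence of $W_\bullet\mathcal F$ degenerates at $E_2$.*

*(b) The isomorphisms on cohomology induced by (5) are homogeneous, up to a fixed shift.*

*(c) $\mathbb H^*(\mathbf 1)$ satisfies hard Lefschetz. So does the cohomology of each perverse direct image of $\bar P(\mathbf 1)$ on a projective variety.*

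*Proof.* **Step 1: trivializations.** Write
$$P(\mathcal F)=\mathcal K\otimes^L(\mathcal B\boxtimes\mathcal F).$$
Here $\mathcal K$ is the external product of the kernels and ends. The module $\mathcal B$ is the product of the diagonal bimodules on a product $\Sigma$ of copies of $M\times M^{op}$. Let $X$ be the support of $\mathcal B$. The support of $\mathcal K$ is a smooth family of Lagrangians in $\Sigma$, parametrized by $Q$.

Near a point of $\tilde Z$, choose a Lagrangian fibration $\Sigma\to X$ transverse to $X$ and to this family. It identifies $\Sigma$ locally with $T^*X$, and the support of $\mathcal K$ with the graph of $df$, where $f$ is a function on $X\times Q$ vanishing at the point.

A *trivialization* is such a chart, together with a quantization of it and isomorphisms
$$\mathcal B\cong\mathcal O_X((\hbar)),\qquad\mathcal K\cong\Omega_{X\times Q}((\hbar))e^{f/\hbar}.$$
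It identifies $P(\mathcal F)$ with $P_f(\mathcal O_X\boxtimes\mathcal F)$. Inner automorphisms act trivially on a tensor product. So by (D1), the chart determines this identification up to a scalar independent of $\mathcal F$.

**Step 2: change of trivialization.** A *family* of trivializations over a domain $D\subset\mathbb C$ is a trivialization of the constant data $\mathcal K\boxtimes\Omega_D$, $\mathcal B\boxtimes\mathcal O_D$ on $\Sigma\times T^*D$ that fixes the coordinate $\zeta$ of $D$. It restricts to a trivialization at each $\zeta$.

Any two charts are joined by a family of charts. Indeed, the transition fixes $X$ pointwise, so it has a generating function $x\cdot p+S(x,p)$ with $S=O(p^2)$. Replace $S$ by $\zeta S$, and follow a path from $0$ to $1$ avoiding the finitely many $\zeta$ where transversality fails. Locally in $\zeta$, this lifts to a family of trivializations.

The Hamiltonian of a family vanishes to second order on $X$. Its potential $f(x,q,\zeta)$ therefore satisfies $\partial_\zeta f\in(\partial_xf)^2$. Write
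$$\partial_\zeta f=-\sum a_j\,\partial_{x_j}f,\qquad a_j\in(\partial_xf).$$
The flow of $\partial_\zeta+\sum a_j\partial_{x_j}$ lies over $Q$, fixes the locus $\partial_xf=0$, and makes $f$ independent of $\zeta$.

After this flow, the family gives an isomorphism $P\boxtimes k_D\cong P_f\boxtimes k_D$. A morphism between such pullbacks of perverse sheaves is constant in $\zeta$. Hence two members of a family differ exactly by a biholomorphism over $Q$ matching their potentials. Such a map preserves the complex form of Proposition 3.1, both Hodge structures, the monodromy, and the polarization when $\mathcal F$ is pure.

Call trivializations *equivalent* if they are connected by families, inner automorphisms, and scalars in the group $\mu$ of roots of unity.

Suppose a trivialization is equivalent to $c$ times itself. Take for $\mathcal F$ the skyscraper at the given point of $Q$; equivariance plays no role locally. Then a biholomorphism acts on a nonzero sheaf of vanishing cycles as $c$ times a root of unity. It preserves the real structure and the pairing, so $c\in\mu$.

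The equivalence classes therefore form a locally constant torsor $\varepsilon_\lambda$ on $\tilde Z$ under $\mathbb C((\hbar))^\times/\mu$.

**Step 3: this torsor is trivial.** The supports of $\mathcal K$ and $\mathcal B$ have $H_1=0$. So by (D1), $\varepsilon_\lambda$ depends only on these Lagrangians and on $\mathcal D$. We make three observations.

First, $\varepsilon_\lambda\cong\varepsilon_{\lambda'}$ if $\lambda-\lambda'$ is rational. Local isomorphisms between the two quantizations differ by inner automorphisms, and so define a class in $H^2(M,\mathbb C[[\hbar]]^\times)$. This class is $\mathbb S$-invariant, hence constant in $\hbar$. By the construction of the period map [BK], it equals $\exp(\pm2\pi i(\lambda-\lambda'))$. It can thus be represented by a $\mu$-valued cocycle. Simple modules for the two algebras, and their trivializations, then correspond up to roots of unity.

Second, the holonomies lie in $\mathbb C^\times/\mu$. Transport by $s\in\mathbb S$ rescales $\hbar$ in each holonomy. It preserves all the Lagrangians except the discs, which move in a family. Adjoining $s$, near $1$, to the parameters $Q$ shows that the holonomy is constant in this family. So each holonomy is invariant under rescaling $\hbar$.

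Third, apply $\mathbb D$ and then $\hbar\mapsto-\hbar$. This replaces $\lambda$ by $-\lambda$ [BPW, 3.2]. It takes trivializations to trivializations with the same potential, and families to families. It replaces a scalar $c(\hbar)$ by $c(-\hbar)^{-1}$.

Together these show that every holonomy satisfies $c=c^{-1}$ in $\mathbb C^\times/\mu$. That group is torsion free, so $\varepsilon_\lambda$ is trivial.

Choose a section of $\varepsilon_\lambda$. By Step 2, the local Hodge modules $\phi_f$ and $\phi_f^\natural$ glue to complex forms of $P(\mathcal F)$, functorially in $\mathcal F$. Roots of unity are unitary, so for pure $\mathcal F$ the polarizations glue too.

**Step 4: descent.** An element $h\in H$ takes trivializations to trivializations. Hence $h^*P\cong P$ is locally a scalar times a Hodge isomorphism. It is also parallel transport along orbits, so it preserves the complex form and the pairing. The scalar therefore lies in $\mathbb C$, and the filtrations are $H$-invariant.

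Restriction to local slices is noncharacteristic and gives Hodge modules on $Z$. Taking invariants under the finite stabilizers gives Hodge modules on its projective coarse space. Saito's theorem now proves (c).

**Step 5: gradings.** Let $W^H$ be the weight filtration of the mixed Hodge structure on $\mathbb H^n(\mathcal F)$, with a constant shift. For $\mathcal F$ pure of weight $w$, it is the monodromy filtration centred at $w+n$.

A morphism of mixed Hodge structures commuting with $N$ vanishes if it goes from centre $w$ to a smaller centre $w'$. Indeed, a primitive vector of weight $w+j$ is killed by $N^{j+1}$, while $N^{j+w-w'}$ is injective in that weight on the target. Between equal centres, kernels and cokernels again have that centre.

The spectral sequence of $W_\bullet\mathcal F$ therefore degenerates at $E_2$, and $W^H$ is the monodromy filtration relative to $W$. Let $\sigma$ act by $p+q$ on the summand $I^{p,q}$ of Deligne's bigrading for the $\natural$-structure. Deligne's lemma gives (a).

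For (b), use product charts. Restriction to $q_i=0$ and external product both preserve equivalence of trivializations. So on each connected component, (5) is a scalar times the isomorphism of Proposition 3.1. It therefore respects $W$, $N$ and $\sigma$, and hence the resulting grading. ∎

The sheaf in Theorem B is $\bar P(\mathbf 1)$ on $Z_{\alpha\gamma}$. For $\gamma\neq\alpha$ with $l(\gamma)\le l(\alpha)$, this space is empty.

## 5. Standard objects and a decomposition theorem

On $\mathbb A^1$, let $J_!$ and $J_*$ be the two extensions of $\mathbb C[1]$ from $q\neq0$. We use the same symbols for their external powers.

Let $\mathcal F=\boxtimes\mathcal F_i$, where each factor is $J_!$, $J_*$ or $\mathbb C[1]$. Over $U_b$, the $q_i$ with $i>b$ are nonzero and can be gauged to $1$. In particular, $\Phi_\alpha(\mathcal F)=\delta_{X_\alpha}$ on $U_{l(\alpha)}$.

For $l(\gamma)=b>l(\alpha)$, formula (4) identifies $F_\gamma\Phi_\alpha(\mathcal F)$ with the direct image of the descent of $P(\mathcal F_{<b})\boxtimes\mathcal F_b$ under the proper map
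$$\rho:(\tilde Z_{\alpha\gamma}\times\mathbb A^1)/H\to Y_\gamma,\qquad (\ldots,z_{b-1},q_b)\mapsto q_b^{-1}z_{b-1}.$$
Since $z_{b-1}\ne\gamma$, the fibre over $\gamma$ is $\{q_b=0\}$. Thus
$$s_\gamma\Phi_\alpha(\mathcal F)=\mathbb H_{\alpha\gamma}(\mathcal F_{<b})\otimes i_0^*\mathcal F_b,\qquad c_\gamma\Phi_\alpha(\mathcal F)=\mathbb H_{\alpha\gamma}(\mathcal F_{<b})\otimes i_0^!\mathcal F_b. \tag{7}$$

**Proposition 5.1.** *We have $\Phi_\alpha(J_!)=\Delta_\alpha$ and $\Phi_\alpha(J_*)=\nabla_\alpha$, and the natural map between them is nonzero. The spaces $\mathbb H'_\alpha(J_!)$ and $\mathbb H'_\alpha(J_*)$ lie in degree $0$, and the natural map between them is nonzero.*

*Proof.* Let $C=\Phi_\alpha(J_!)$. By (7), $s_\gamma C$ is $k$ for $\gamma=\alpha$ and zero otherwise. Apply Lemma 1.1(c) to the cohomology objects of $C$.

The top cohomology object maps nontrivially to some costandard object, so it is $H^0C$. The truncation triangle gives
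$$\dim\operatorname{Hom}(H^0C,\nabla_\gamma)=\delta_{\alpha\gamma},\qquad \operatorname{Ext}^1(H^0C,\nabla_\gamma)=0.$$
Hence $H^0C=\Delta_\alpha$. Then all $s_\gamma$ kill $\tau_{<0}C$, so this truncation vanishes.

The case of $J_*$ is dual. The natural map is an isomorphism on $U_{l(\alpha)}$. For the last assertion, reverse the chain and apply the result to right modules supported on $M^-$. ∎

**Theorem 5.2.** *The complex $B_\alpha=\Phi_\alpha(\mathbf 1)$ is a direct sum of shifted simple objects, and $H^{-n}B_\alpha\cong H^nB_\alpha$.*

*Proof.* The relatively ample class $\ell$ of Lemma 2.1 acts on $B_\alpha$. By Theorem 4.1(c), the map $\ell^n:H^{-n}B_\alpha\to H^nB_\alpha$ becomes an isomorphism under $m$, so it is one. Deligne's splitting criterion gives $B_\alpha\cong\bigoplus H^nB_\alpha[-n]$.

Fix $\mathcal L=H^nB_\alpha$. We claim that $H^0c_\gamma\mathcal L\to H^0s_\gamma\mathcal L$ is an isomorphism for every $\gamma$. This is clear if $l(\gamma)\le l(\alpha)$.

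Otherwise, $F_\gamma B_\alpha$ is a $\mathbb T$-equivariant direct image under $\rho$, and $\mathbb T$ acts trivially on the zero section $Z_{\alpha\gamma}$. Its equivariant stalk and costalk are therefore free over $H^*_{\mathbb T}(pt)=k[u]$. The class $\ell$ is equivariant, so the perverse sheaf $F_\gamma\mathcal L$ is a shifted direct summand in the equivariant derived category.

Hence the equivariant stalk $\mathsf S$ and costalk $\mathsf C$ of $F_\gamma\mathcal L$ are free. By perversity, $\mathsf C$ lies in degrees $\ge0$. There is an exact sequence
$$0\to\mathsf C\to\mathsf S\to H^{*+1}\big((Y_\gamma\setminus\gamma)/\mathbb T,\ \bar F\big)\to0,$$
where injectivity holds because the last term is torsion. Here $\bar F$ is a perverse direct image of $\bar P(\mathbf 1)$ from $Z_{\alpha\gamma}$ to a weighted projective space.

By Theorem 4.1(c), $u$ is an isomorphism from degree $-2$ to degree $0$ of the last term. Surjectivity gives $\mathsf S^0=\mathsf C^0+u\mathsf S^{-2}$. Injectivity, together with $\mathsf C^{-2}=0$, shows that the sum is direct. This proves the claim.

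By Lemma 1.1(c) and Yoneda's lemma, the map in the claim is a scalar multiple of the one given by composition,
$$\operatorname{Hom}(\Delta_\gamma,\mathcal L)\times\operatorname{Hom}(\mathcal L,\nabla_\gamma)\to k.$$
So these pairings are perfect. Choose $\gamma$ minimal among the labels in the head or socle of $\mathcal L$. Every map $\Delta_\gamma\to\mathcal L$ or $\mathcal L\to\nabla_\gamma$ then factors through $L_\gamma$. Thus $L_\gamma$ splits off, and induction on length shows that $\mathcal L$ is semisimple. ∎

*Proof of Theorem B.* Let $\mathsf n_{\alpha\beta}$ be the graded multiplicity of $L_\beta$ in $B_\alpha$. It is unitriangular, since $B_\alpha=\delta_{X_\alpha}$ on $U_{l(\alpha)}$, and it is invariant under $v\mapsto v^{-1}$ by Theorem 5.2. Now apply $c_\gamma$, using (7) and $i_0^!\mathbb C[1]=\mathbb C[-1]$. ∎

## 6. The grading

Let $R=\operatorname{End}(m)$, so that $\mathcal O\simeq R\text{-mod}$. Theorem 4.1 and Proposition 5.1 grade the vector spaces $m\Delta_\alpha$ and $m\nabla_\alpha$.

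**Proposition 6.1.** *The algebra $R$ has a grading for which these are graded modules, and for which the projectors onto the $m_\gamma$ have weight $0$.*

*Proof.* **A tilting object.** Let $\Psi$ be the perverse nearby cycles of the constant sheaf for $q_1\cdots q_r$ on $\mathbb A^r$. Its restriction to $\{q_i=0\}$ is the $*$-extension from the open stratum. Stratify the divisor by the last vanishing coordinate. This filters $\Psi$ with subquotients
$$J_*^{\boxtimes(i-1)}\boxtimes\mathbb C_0\boxtimes J_!^{\boxtimes(r-i)}.$$
Duality gives a second filtration with $!$ and $*$ exchanged.

By (5) and Proposition 5.1, $\mathcal T=\Phi'(\Psi)$ lies in degree $0$. It has two filtrations, with subquotients
$$\mathbb H'_\beta(J_*)\otimes\Delta_\beta\qquad\text{and}\qquad\mathbb H'_\beta(J_!)\otimes\nabla_\beta. \tag{8}$$
By Lemma 1.1(a), $\mathcal T$ lies in $\mathcal O$, and it is tilting. The composite
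$$\mathbb H'_\beta(J_!)\otimes\Delta_\beta\to\mathcal T\to\mathbb H'_\beta(J_*)\otimes\nabla_\beta$$
is nonzero, so every indecomposable tilting object is a summand of $\mathcal T$.

Put $E=\operatorname{End}\mathcal T$. Then $R=\operatorname{End}_E(m\mathcal T)$ by Ringel's double centralizer theorem. Since $J_!$ and $J_*$ have the same class in the Grothendieck group of perverse sheaves,
$$\dim E=\sum_\beta(\dim\mathbb H'_\beta(J_!))^2.$$

It suffices to show that $E$ is a graded subalgebra of $\operatorname{End}(m\mathcal T)$. Then its commutant $R$ is graded, and (8) gives filtrations of $m\mathcal T$ by graded submodules. By Theorem 4.1(b), their subquotients carry the tensor product gradings, which proves the proposition.

**A deformation.** Add a coordinate $g\in\mathbb C^\times$ to $Q$, with the kernels constant in $g$. Let $H$ scale $g$ so that $G=g\prod q_i^{w_i}$ is invariant.

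Formula (3) identifies the tautological lines at $z_0$ and $z_r$, and $g$ times this identification is $H$-invariant. Fix vectors in the lines at the centres of the left discs. Then the quotient of the support maps properly to the $\mathbb C^\times$-bundle $\mathbb L\to M$ of the tautological line bundle. So $\Phi'$ now takes values in sheaves of $\mathcal D$-modules on $\mathbb L$. We compute $m$ at fixed lifts of the disc centres, that is, on the graph of a function $g$ on $\tilde Z$.

Let $\mathrm{Log}_n(G)$ be the logarithmic variation "$G^t$". It has rank one over $\mathbb C[t]/t^n$, and $t$ has weight $-2$. Let $\Psi_n$ be its nearby cycles along $\prod q_i$, shifted so that $\Psi_1$ is the pullback of $\Psi$. This is an equivariant Hodge module, filtered by Tate twists of $\Psi_1$.

Theorem 4.1 applies to these coefficients with the same proof. The torsor $\varepsilon_\lambda$ is pulled back from $\tilde Z$, restriction to the graph of $g$ is noncharacteristic, and all pure subquotients come from $Q$.

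Put $\mathcal T_n=\Phi'(\Psi_n)$. These are modules in degree $0$, locally pulled back from holonomic modules supported on $M^+$. There are exact sequences
$$0\to\mathcal T_n\xrightarrow{t^j}\mathcal T_{n+j}\to\mathcal T_j\to0. \tag{9}$$
Thus $\mathsf T=\varprojlim m\mathcal T_n$ is the completion of a graded free $k[t]$-module, and $\mathsf T/t=m\mathcal T$.

On the open stratum of $\{q_i=0\}$, the sheaf $\Psi_n$ is $\mathrm{Log}_n\big(g\prod_{j\ne i}q_j^{w_j-w_i}\big)$. Let $\Psi_n^!$ and $\Psi_n^*$ be the sums over $i$ of its $!$- and $*$-extensions. There are natural maps
$$\Psi^!_n\xrightarrow{\ \mathsf i\ }\Psi_n\to\Psi_n^*.$$
The logarithm of the monodromy in each $q_j$ is a nonzero multiple of $t$. In one variable there is a natural map $j_*\to j_!$ whose composite with $j_!\to j_*$ is this logarithm. Taking products, we get compatible maps $\mathsf r:\Psi_n\to\Psi^!_n$ with $\mathsf r\,\mathsf i=t^{r-1}$.

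Cut the chain at $\beta$ and write $g=g_-g_+$ accordingly. By (5),
$$\Phi'(\Psi^!_n)=\bigoplus_\beta \mathsf V'_{\beta,n}\otimes_{k[t]/t^n}\Delta_{\beta,n},$$
where the two factors are flat deformations of $\mathbb H'_\beta(J_!)$ and $\Delta_\beta$. Let $\mathsf V'_\beta=\varprojlim\mathsf V'_{\beta,n}$ and $\mathsf V_\beta=\varprojlim m\Delta_{\beta,n}$. The map $\mathsf i$ induces a homogeneous map
$$\bigoplus_\beta\mathsf V'_\beta\otimes_{k[[t]]}\mathsf V_\beta\to\mathsf T.$$
It is injective because $\mathsf r\mathsf i=t^{r-1}$, and the ranks agree by (8). So it is an isomorphism after inverting $t$.

**An order.** Define
$$\tilde E=\Big\{e\in\bigoplus_\beta\operatorname{End}(\mathsf V'_\beta)[t^{-1}]\ :\ (e\otimes1)\,\mathsf T\subset\mathsf T\Big\}.$$
This is a saturated subalgebra of $\operatorname{End}(\mathsf T)$ of rank $\dim E$, defined by homogeneous data. So $\tilde E/t$ is a graded subalgebra of $\operatorname{End}(m\mathcal T)$ of dimension $\dim E$. It remains to show that it lies in $E$.

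Take $e\in\tilde E$, and choose $j$ so that $t^je$ preserves every $\mathsf V'_\beta$. Then $\mathsf i\,(t^je\otimes1)\,\mathsf r$ is a compatible system of endomorphisms of the $\mathcal T_n$. It acts on $\mathsf T$ as $t^{j'}e$, where $j'=j+r-1$.

Since $m$ is faithful, this endomorphism vanishes on $\mathcal T_{j'}$. By (9) it is divisible by $t^{j'}$. The quotient gives an endomorphism of $\mathcal T$ that acts on $m\mathcal T$ as $e$ modulo $t$. It lies in $E$ by Lemma 1.1(a). ∎

**Proposition 6.2.** *The algebra $R$ has weights $\le0$, and $R_0$ is semisimple.*

*Proof.* The module $J_!$ has weights $\le0$, and its weight $0$ quotient is $\mathbf 1$. By Theorem 4.1(a), $m\Delta_\alpha$ has weights $\le0$, and its negative part is the kernel of $m\Delta_\alpha\to mH^0B_\alpha$. The image of this map is nonzero, and it is semisimple by Theorem 5.2. So it is $mL_\alpha$.

Thus $L_\alpha$ lies in weight $0$ and $\operatorname{rad}\Delta_\alpha$ lies in negative weights. Dually, $\nabla_\alpha$ has its socle in weight $0$ and $\nabla_\alpha/L_\alpha$ in positive weights.

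In a highest weight category, $\operatorname{Ext}^1(L_\alpha,L_\gamma)$ equals $\operatorname{Hom}(\operatorname{rad}\Delta_\alpha,L_\gamma)$ or $\operatorname{Hom}(L_\alpha,\nabla_\gamma/L_\gamma)$, according to the order. Hence $R/\operatorname{rad}R$ has weight $0$, and $\operatorname{rad}R/\operatorname{rad}^2R$ has negative weights. ∎

## 7. Theorem A for rational periods

For a graded $R$-module, let $\operatorname{ch}\in\mathbb Z[v^{\pm1}]^I$ record the graded dimensions of its components $m_\gamma$. By triangularity of supports, the vectors $\operatorname{ch}\nabla_\gamma$ are linearly independent. We place semisimple objects in weight $0$.

For a mixed Hodge module $\mathcal F$, put
$$\chi(\mathcal F)=\Big(\sum_{w,n}v^w(-v)^n\dim m_\gamma H^n\Phi_\alpha(\operatorname{gr}^W_w\mathcal F)\Big)_\gamma.$$
This is additive in $\mathcal F$ and multiplicative under (5). By Theorem 4.1(a), $\chi(J_*)=\operatorname{ch}\nabla_\alpha$.

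On $\mathbb A^1$, the quotient $J_*/\mathbb C[1]$ is a skyscraper of relative weight $1$. Replace the factors of $\mathbf 1$ by $J_*$ one at a time, starting from the right. The $b$-th step contributes a term $\mathbf 1_{<b}\boxtimes\mathbb C_0\boxtimes (J_*)_{>b}$ with coefficient $-v$. By (5),
$$\sum_n(-v)^n\operatorname{ch}H^nB_\alpha=\chi(\mathbf 1)=\sum_\gamma\mathsf b_{\alpha\gamma}(-v)\operatorname{ch}\nabla_\gamma.$$
Use Theorem B and cancel the unitriangular matrix $\mathsf n(-v)$. This gives
$$\operatorname{ch}L_\beta=\sum_\gamma\mathsf p_{\gamma\beta}(-v)\operatorname{ch}\nabla_\gamma. \tag{10}$$

Fix $\beta,\gamma$. Let $e_{n,j}$ be the dimension of the graded group $\operatorname{Ext}^n(\Delta_\gamma\langle j\rangle,L_\beta)$, where $\langle j\rangle$ raises weights by $j$. By Proposition 6.2, the $n$-th term of the minimal projective resolution of $\Delta_\gamma$ is generated in weights $\le-n$. So $e_{n,j}=0$ for $j<n$.

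Expand $L_\beta$ in costandard objects in the graded Grothendieck group and compare with (10). We obtain
$$\sum_{n,j}(-1)^ne_{n,j}\,(v^j-v^n)=0.$$
Suppose that some $e_{n,j}$ with $j>n$ is nonzero, and take the least such $n$. Then the coefficient of $v^n$ on the left is nonzero, a contradiction. So every standard module has a linear projective resolution.

The same argument with $J_!$, $s_\gamma$ and $v^{-1}$ shows that every costandard module has a linear injective resolution. Reverse the sign of the grading and pass to the basic algebra. This proves that $\mathcal O$ is standard Koszul over $k$.

Finally, the existence of such a grading on an algebra of given dimension, with given ordered idempotents, is a first-order condition on the structure constants. Here we use that the global dimension is at most $2|I|$. The condition therefore descends from the algebraically closed field $k$ to $\mathbb C$. ∎

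## 8. Arbitrary periods

Let $\eta$ be the ample class of our embedding. Let $\Lambda$ be the smallest affine subspace defined over $\mathbb Q$ that contains $\lambda$. Write $\alpha\sim\beta$ if $\kappa_\alpha-\kappa_\beta$ is an integer at $\lambda$. In that case the difference is constant on $\Lambda$.

Let $\Lambda^\circ\subset\Lambda$ be the set of periods at which no other difference is an integer. It contains a Zariski dense set of rational points. It also contains the Zariski dense set $\Lambda\cap(\lambda+H^2(M,\mathbb Z))$.

Translate $\lambda$ and $\Lambda$ by a large integer multiple of $\eta$. We may then assume two things.

1. If $\alpha\sim\gamma$ and $l(\alpha)<l(\gamma)$, then $\kappa_\alpha-\kappa_\gamma>0$.
2. On a dense open subset $\Lambda'\subset\Lambda$, derived localization holds, $\mathcal O_a$ is highest weight, and $D^b(\mathcal O_a)\to D^b(A\text{-mod})$ is fully faithful.

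The second is possible because these conditions hold generically on $\Lambda+\mathbb C\eta$ [BLPW, 5.3, 5.12, 5.13 and Appendix A].

**Lemma 8.1.** *For periods in $\Lambda^\circ\cap\Lambda'$, derived localization is an equivalence of highest weight categories $\mathcal O_a\simeq\mathcal O_g$.*

*Proof.* By (1) of the list above, some total order refines both the level order and the order by $\kappa$ within each class. Both categories are highest weight for it.

The module $\Theta_\gamma$ contains $L_\gamma$ once, and its other composition factors have smaller highest weight. Let $C_\beta$ be the derived localization of the algebraic standard module with label $\beta$. By Lemma 1.1(c), $\operatorname{RHom}(C_\beta,\nabla_\gamma)$ vanishes for $\gamma<\beta$ and is $\mathbb C$ for $\gamma=\beta$. So there is a triangle
$$C'\to C_\beta\to\Delta_\beta,$$
with $C'$ in the triangulated category generated by the $\Delta_\gamma$ with $\gamma>\beta$.

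By descending induction, $\Delta_\gamma=C_\gamma$ for these $\gamma$. Hence $\operatorname{RHom}(\Delta_\gamma,-)$ kills both $C_\beta$ and $\Delta_\beta$, and so $C'=0$. A derived equivalence that preserves standard objects is exact. ∎

We now put these categories in an algebraic family. Let $A_\Lambda$ be the section algebra over $\mathbb C[\Lambda]$, and define
$$\Pi_\alpha=A_\Lambda\big/\big(A_\Lambda A_\Lambda^{>j}+A_\Lambda(\xi-\kappa_\alpha)^{j'}\big).$$
Take $j$ larger than all the integer differences $\kappa_\beta-\kappa_\alpha$. The graded components of $A_\Lambda/A_\Lambda A_\Lambda^{>j}$ are finite over $\mathbb C[\Lambda]$, as in [BLPW, Appendix A]. Take $j'$ larger than the number of generators of its degree zero component.

At a point of $\Lambda^\circ$, the module $\Pi_\alpha$ represents the generalized $\kappa_\alpha$-eigenspace functor on $\mathcal O_a$. So on $\Lambda^\circ\cap\Lambda'$, the sum $\bigoplus\Pi_\alpha$ is a projective generator. For $\alpha\sim\beta$, the space $\operatorname{Hom}(\Pi_\alpha,\Pi_\beta)$ is the component of $\Pi_\beta$ of degree $\kappa_\alpha-\kappa_\beta$; otherwise it is zero.

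The endomorphism algebras of these generators are thus the fibres of one finite $\mathbb C[\Lambda]$-algebra. Their highest weight structures are determined by the idempotents $\operatorname{id}_{\Pi_\alpha}$ and the order by $\kappa$.

Standard Koszulity is a first-order condition, so by Chevalley's theorem it holds on a constructible subset of $\Lambda$. By §7 and Lemma 8.1, this subset contains a Zariski dense set of rational points. It therefore contains a dense open set. That open set meets $\Lambda'\cap(\lambda+H^2(M,\mathbb Z))$ in some point $\lambda'$, which lies in $\Lambda^\circ$. Then
$$\mathcal O_g(\lambda)\simeq\mathcal O_g(\lambda')\simeq\mathcal O_a(\lambda')$$
is standard Koszul. This proves Theorem A. ∎
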